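\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\Fp{{\bf F}_p}
\def\Lm{\Lambda}
\def\Om{\Omega}
\def\ga{\gamma}
\def\sg{\sigma}
\def\ep{\epsilon}
\def\CG{{\rm CG}}
\def\im{{\rm im}\,}
\def\hb{\hfill\vrule height0.18cm width0.14cm\medskip}
\def\head#1{\medskip{\bf #1}}

\title{Infinitely many closed geodesics on Finsler manifolds\\
with finite non-cyclic fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\it We prove that every Finsler metric, reversible or not, on a compact manifold with
finite non-cyclic fundamental group has infinitely many distinct prime closed geodesics.
No curvature or non-degeneracy condition is imposed. Consequently, among compact
$3$-manifolds and among spherical space forms of all dimensions, the lens spaces are the
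only ones which carry a Finsler metric with finitely many closed geodesics.}
\end{abstract}

{\bf Key words}: Closed geodesics, irreversible Finsler metrics, space forms,
free loop spaces, Smith theory.

{\bf 2020 Mathematics Subject Classification}: 53C22, 53C60, 58E05, 58E10.

\section{Introduction and main results}

Every compact Finsler manifold has a closed geodesic, by the minimax arguments of
G. D. Birkhoff and of L. Lyusternik and A. Fet. The central problem of the subject is to
decide when there must be infinitely many. Throughout, manifolds are connected, have no
boundary, and have dimension at least $2$. A closed geodesic $c:S^1=\R/\Z\to M$ is
{\it prime} if it is not an iterate $b^m(t)=b(mt)$ with $m\ge2$. Two prime closed
geodesics are {\it distinct} if they do not differ by a shift of the parameter. We write
$\CG(M,F)$ for the set of distinct prime closed geodesics of a Finsler metric $F$.

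For Riemannian metrics the classical conjecture says that this set is always infinite.
V. Bangert \cite{Ban} and J. Franks \cite{Fra} proved it on $S^2$. Recent preprints give
it for all spheres and all compact $3$-manifolds \cite{OAI}, and for simply connected
compact symmetric spaces of rank one \cite{CDZ}.

For irreversible Finsler metrics the corresponding statement is false. A. Katok \cite{Kat}
found metrics on $S^n$ with exactly $2[(n+1)/2]$ prime closed geodesics (cf. \cite{Zil}).
On $S^2$ the number is always two or infinity (\cite{BaL}, \cite{CHHL}). In higher
dimensions, H. Duan and Y. Long \cite{DuL} study the existence of a second closed geodesic
on simply connected manifolds. They also record Long's conjecture that
\begin{equation}\label{1.1}
{}^{\#}\CG(M,F)\in[p_n,q_n]\cup\{+\infty\},\qquad n=\dim M,
\end{equation}
for suitable integers $p_n\le q_n$ with $p_n\to+\infty$. Behind this conjecture lies a more
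basic question: {\it on which manifolds can the finite alternative occur?}
The classical restrictions are the following.

\head{Theorem A.} (\cite{GrM}, \cite{ViS}, and \cite{Mat} for Finsler metrics) {\it If a
compact simply connected Finsler manifold $N$ has finitely many prime closed geodesics,
then $H^*(N;\Q)\cong\Q[x]/(x^{h+1})$ for some $h\ge1$ and some $x$ of degree $d\ge2$.}

\head{Theorem B.} (\cite{BaH}, \cite{RaT}) {\it A compact Finsler manifold $M$ has
infinitely many prime closed geodesics if $\pi_1(M)\cong\Z$, or if $\dim M=3$ and
$\pi_1(M)$ is infinite.}

\medskip

These theorems say nothing about a spherical space form $S^n/\Gamma$. Indeed the Betti
numbers of its free loop space are bounded over every field. For irreversible metrics on
such manifolds we know only of finite lower bounds, mostly for bumpy metrics
(cf. \cite{LLX}, \cite{LiQ}, \cite{DLW}). Our main result is the following.

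\head{Theorem 1.1.} {\it Let $M$ be a compact manifold whose fundamental group is finite
and not cyclic. Then every Finsler metric on $M$, reversible or not, has infinitely many
distinct prime closed geodesics.}

\medskip

Katok's metrics descend to cyclic quotients of spheres, so the condition on the group is
optimal. We call every $S^n/\Gamma$, with $\Gamma\subset O(n+1)$ cyclic and acting freely,
a {\it lens space}. This includes $S^n$ and $\R P^n$.

\head{Theorem 1.2.} {\it Let $M$ be a compact $3$-manifold, or a spherical space form of
any dimension. Then $M$ carries a Finsler metric with finitely many prime closed
geodesics if and only if it is diffeomorphic to a lens space.}

\head{Corollary 1.3.} {\it A residually finite group is the fundamental group of a compact
Finsler manifold with finitely many prime closed geodesics if and only if it is finite
cyclic.}

\medskip

For example, every Finsler metric on the Poincar\'e homology sphere has infinitely many
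closed geodesics. For residually finite fundamental groups, these results reduce
(\ref{1.1}) to the finite cyclic case. We do not settle (\ref{1.1}) in that case, which
includes the spheres.

The proof of Theorem 1.1 is by contradiction. By Theorem A we may assume that the
universal cover $N$ is a rational homology sphere of odd dimension $n$. Let $K(t)$ be the
space of mod $p$ homology classes of loops of length less than $t$ which vanish in the
whole free loop space. There are four steps.

(i) A null-homologous $j$-cycle of based loops in $N$ can be filled with an increase of
length of order $\log j$. When there are finitely many prime closed geodesics, it follows
that $\dim K(t)$ is bounded in $t$.

(ii) A Smith inequality holds for $K(t)$: the dimension of its even part does not decrease
when $t$ is replaced by $pt$. By (i), equality holds on arbitrarily long intervals.

(iii) For $n\ge5$, equality determines how the critical modules are attached in certain
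degrees. As a result, a one-dimensional representation of $\pi_1(M)$ is an integral
combination of representations induced from stabilizers of closed geodesics. These
stabilizers are cyclic, and for a suitable $p$ this forces $\pi_1(M)$ to be cyclic.

(iv) For $n=3$ the degrees needed in (iii) do not exist. We use instead that the double of
every loop in $\R P^3$ is contractible. This forces $K(t)$ to vanish on long intervals in
the non-contractible component, and yields a closed geodesic invariant under all deck
transformations.

The use of Smith inequalities against a bound on bars is due to E. Shelukhin \cite{She}.
The device of following a maximal dimension along the intervals $p^kI$ comes from the work
of E. \c{C}ineli, V. Ginzburg and B. G\"urel \cite{CGG} on star-shaped domains, where the
total homology vanishes. Step (i) is a companion, for vanishing classes, of the resonance
theorem of N. Hingston and H.-B. Rademacher \cite{HiR} (cf. also \cite{COS}). The
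obstruction in (iii) is a version of the Artin exponent of T. Y. Lam \cite{Lam}. We use no
result of \cite{DuL}, \cite{OAI} or \cite{CDZ}. We have not compared our proofs with those
of the last two papers, whose main theorems concern Riemannian metrics, and the techniques
may overlap.

Section 2 collects the facts we need on critical modules and loop spaces. Sections 3 and 4
carry out (i) and (ii), and Section 5 treats (iii) and (iv). The main results are proved in
Section 6.

Unless other coefficients are shown, homology and cohomology are singular, with
coefficients in the prime field $\Fp$. The cyclic subgroup of order $m$ of $S^1$ is $\Z_m$,
and $H^*_{S^1}$, $H^*_{\Z_p}$ denote Borel cohomology. The length of a path $\ga$ is
$L(\ga)$.

\section{Critical point theory of closed geodesics}

\subsection{Critical modules and bars}

Let $(P,F)$ be a compact Finsler manifold of dimension $n$. On the manifold $\Lm P$ of
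$H^1$-loops consider the energy $E(\ga)=\frac12\int_{S^1}F(\ga,\dot\ga)^2dt$. For a
component $X$ of $\Lm P$ and $t>0$ put
\begin{equation}\label{2.1}
X_t=\{\ga\in X\,|\,E(\ga)<t^2/2\},\qquad K_j(X,t)=\ker\big(H_j(X_t)\to H_j(X)\big).
\end{equation}
The action of $S^1$ defines an operator $\Delta$ of degree $1$ on the homology of every
invariant pair, sending $z$ to the image of $[S^1]\times z$. It commutes with equivariant
maps and, up to sign, with boundary maps.

The {\it critical module} of a closed geodesic $c\in X$ of length $s$ is
$$C_*(c)=H_*(X_s\cup S^1\cdot c,\;X_s).$$
Here we do not divide by the circle action. The mean index of $c$ is
$\hat i(c)=\lim_m i(c^m)/m$, where $i$ is the Morse index. A {\it critical length} is the
length of a closed geodesic, prime or not.

\head{Lemma 2.1.} (cf. \cite{GrM}, \cite{Mat}, \cite{Rad}, \cite{BaL}) {\it Suppose that
$\CG(P,F)$ is finite.

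(i) Each $H_*(X_t)$ is finite dimensional, and for small $t$ it is $H_*(P)$ or $0$. If
$[a,b)$ contains no critical length, then $H_*(X_b,X_a)=0$. If it contains exactly one,
say $s$, then inclusions induce
\begin{equation}\label{2.2}
H_*(X_b,X_a)\cong\bigoplus C_*(c),
\end{equation}
with one summand for each critical circle $S^1\cdot c\subset X$ of length $s$.

(ii) For a prime closed geodesic $c$, the dimension of $C_*(c^m)$ is bounded in $m$, and
\begin{equation}\label{2.3}
C_j(c^m)\ne0\quad\Longrightarrow\quad |j-m\hat i(c)|\le3n.
\end{equation}

(iii) If $c$ is prime and $p\nmid m$, then $\ker\Delta=\im\Delta$ on $C_*(c^m)$.}

\medskip

Parts (i) and (ii) are the standard Gromoll--Meyer theory together with Bott's index
estimates, and hold over every field. For (iii), a neighborhood of $S^1\cdot c^m$ has the
form $S^1\times_{\Z_m}V$ with a slice $V$. Let $V^-$ be the part of $V$ where $E<E(c^m)$.
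Excision and the transfer give
$$C_*(c^m)=H_*(S^1)\otimes H_*(V^-\cup\{c^m\},V^-)_{\Z_m},$$
and $\Delta$ is multiplication by $[S^1]$ in the first factor.

By (i), the system $t\mapsto H_j(X_t)$ is a direct sum of one-dimensional systems supported
on intervals $(s,s']$ or $(s,+\infty)$. These intervals are the {\it bars} of degree $j$.
A left end $s>0$ is the length of some $c$ with $C_j(c)\ne0$. A finite right end is the
length of some $c$ with $C_{j+1}(c)\ne0$. The number of finite bars of degree $j$
containing $t$ is $\dim K_j(X,t)$.

\subsection{The homology of the loop spaces}

We shall use the following condition on a manifold $N$ and a prime $p$.

\medskip

{\bf (S)} {\it $N$ is compact and simply connected of odd dimension $n\ge3$, and some map
$f:S^n\to N$ induces an isomorphism on mod $p$ homology.}

\medskip

By the rational Hurewicz theorem, a compact simply connected rational homology sphere of
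odd dimension satisfies (S) for all large $p$. We say that a class in $H^*(X)$ {\it lifts}
if it lies in the image of $H^*_{S^1}(X)$.

\head{Lemma 2.2.} {\it Assume (S). Then $H_*(\Om N)=\Fp[U]$ with $\deg U=n-1$. The space
$H_j(\Lm N)$ has dimension one for $j=k(n-1)$ and $j=k(n-1)+n$, $k\ge0$, and is zero
otherwise. Every class of even degree in $H^*(\Lm N)$ lifts.}

\head{Proof.} The multiplicative map $\Om f$ and the equivariant map $\Lm f$ are mod $p$
homology isomorphisms, so we may take $N=S^n$. The first two assertions are then
classical. Moreover $H^*(\Lm S^n;\Z)$ is torsion free. The rational cohomology is the
tensor product of an exterior algebra on a class $x$ of degree $n$ and a polynomial algebra
on $y=\Delta^*x$, and $\Delta^*(xy^k)=y^{k+1}$.

In the integral spectral sequence of the Borel fibration, $d_2$ is $\pm\Delta^*$ times the
generator of $H^2(BS^1;\Z)$. Thus $d_2$ is injective on the odd rows and zero on the even
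rows, and $E_3$ is concentrated in even degrees. Hence every even integral class lifts. Now
reduce mod $p$. \hb

\head{Lemma 2.3.} {\it Let $p=2$. Let $X^0$ and $X^1$ be the components of contractible and
non-contractible loops in $\R P^3$. Both have non-zero homology in every degree $j\ge0$,
and every class in $H^*(X^0)$ lifts.}

\head{Proof.} As $\R P^3=SO(3)$ is a group, each component is homeomorphic to
$SO(3)\times\Om S^3$. This gives the first assertion.

Write $X^0=\Lm S^3/\{\pm1\}$. Let $B\cong\Om S^3$ be the quotient of $\Lm S^3$ by left
multiplication with constant loops. The algebra $H^*(X^0)$ is generated by the class of the
double cover $\Lm S^3\to X^0$ and by the pull-back of $H^*(B)$. The first class lifts,
because the cover is $S^1$-equivariant. The projection $X^0\to B$ is equivariant for the
induced action on $B$. All classes of $B$ lift, since $H^*(B)$ is concentrated in even
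degrees. \hb

\section{Lengths of homologies in loop spaces}

In this section we work with the length $L$ in place of the energy. The inclusion
$X_t\subset\{\ga\in X\,|\,L(\ga)<t\}$ is a weak homotopy equivalence, by the usual
deformation of a compact family to broken geodesics of almost constant speed.

A {\it family} is a system $(V_t)_{t\in\R}$ of graded vector spaces with compatible maps
$V_s\to V_t$ for $s\le t$. It is {\it negligible} if there is a $C$ such that
$V_t\to V_{t+C}$ is zero for all $t$ and in all degrees. Negligible families are closed
under subobjects, quotients and extensions. Let $\cal Q$ be the resulting quotient abelian
category. The shift map $(V_t)\to(V_{t+C})$ is invertible in $\cal Q$. Therefore maps and
homotopies which increase length by a bounded amount may be used freely in $\cal Q$.

Fix $o\in P$. Let $Y\to P$ be one of the following two maps:

(a) the evaluation $X\to P$, $\ga\mapsto\ga(0)$;

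(b) the map which sends a pair $(\ga_1,\ga_2)$ of Moore paths of class $H^1$, from $o$ to
$x$ and from $x$ to $o$, to the point $x$.

Let $Y^t$ be the part of $Y$ with total length less than $t$, and let $Y_o^t$ be its fiber
over $o$.

\head{Lemma 3.1.} {\it Let $(B,B')$ be a finite CW pair and $\phi:B\to P$ a map. There is a
spectral sequence in $\cal Q$, with finitely many columns, converging to the family
$H_*(\phi^*Y^t,\phi^*Y^t|_{B'})$. Its term $E^1$ is a sum of copies of
${\cal H}=(H_*(Y_o^t))_t$, one for each cell of $B\setminus B'$, shifted in degree by the
dimension of the cell. If $P$ is simply connected, then $E^2=H_*(B,B')\otimes{\cal H}$,
naturally in $(B,B')$. The same holds with the pair $(Y,Y^t)$ in place of $Y^t$.}

\head{Proof.} Transport along a path $\alpha$ is given by
$\ga\mapsto\alpha^{-1}\ga\alpha$ in case (a), and by
$(\ga_1,\ga_2)\mapsto(\ga_1\alpha,\alpha^{-1}\ga_2)$ in case (b). It adds
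$L(\alpha)+L(\alpha^{-1})$ to the length.

The tracks of a homotopy of maps from a compact space to $P$ can be replaced continuously
by broken geodesics of bounded length. Hence homotopic maps $B\to P$ have pull-backs which
are fiber homotopy equivalent, by maps and homotopies that increase length by a bounded
amount. It follows that $(B,B')\mapsto H_*(\phi^*Y^t,\phi^*Y^t|_{B'})$ is homotopy invariant
as a functor to $\cal Q$. It has long exact sequences, and satisfies excision by the use of
collars. Over a disk the pull-back is equivalent to a product, and homotopic paths induce
the same transport in $\cal Q$. The skeleton filtration now gives the assertions, as in the
construction of the Serre spectral sequence. \hb

Assume (S), and give $N$ any Finsler metric. Let $\Om$ be the monoid of Moore loops of
class $H^1$ at $o\in N$, and let $\Om^t=\{L<t\}$. Let $A$ be the singular chain algebra of
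$\Om$, with product $\mu$. For integers $t$ we filter $A$ and $A\otimes A$ by
$$A^t=\mbox{chains of }\Om^t,\qquad (A\otimes A)^t=\sum_{r+s=t}A^r\otimes A^s.$$
Thus $A^t=0$ for $t\le0$ and $A^rA^s\subset A^{r+s}$. By the Eilenberg--Zilber and
Mayer--Vietoris theorems, $(A\otimes A)^t$ computes the homology of
$\bigcup_{r+s=t}\Om^r\times\Om^s$. In case (b), this set lies between $Y_o^{t-1}$ and
$Y_o^t$.

Let $T=S^{n-1}\times[0,1]$. By (S) there is a smooth map $\phi:(T,\partial T)\to(N,o)$ of
degree prime to $p$. The loops $u_v=\phi(v,\cdot)$, $v\in S^{n-1}$, define a cycle $u\in A$
of even degree $n-1$. Its homology suspension is non-zero, so we may take $U=[u]$. Define a
chain map on $A\otimes A$ by
$$D(a\otimes b)=au\otimes b-a\otimes ub.$$

\head{Lemma 3.2.} {\it There is an integer $C$ with $u\in A^C$ and the following property.
For every cycle $z\in A^t$ there is a cycle $w\in(A\otimes A)^{t+C}$ such that}
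\begin{equation}\label{3.1}
z\otimes1-1\otimes z\ \mbox{ is homologous to }\ Dw\ \mbox{ in }\ (A\otimes A)^{t+2C}.
\end{equation}

{\bf Proof.} Take $Y$ as in (b) with $P=N$, so that $Y_o=\Om\times\Om$. Cutting a loop at a
variable time is a homotopy in $Y^t$ between the two inclusions of $\Om^t$ into $Y_o^t$.
Hence $z\times1-1\times z$ is the boundary of a class in $H_*(Y^t,Y_o^t)$.

Consider the map of pairs
$$\Theta:(T,\partial T)\times Y_o\to(Y,Y_o),\qquad
\Theta(v,s,a,b)=\big(a\cdot u_v|_{[0,s]},\;u_v|_{[s,1]}\cdot b\big).$$
It covers $\phi$ and is a fiber homotopy trivialization of $\phi^*Y$, with bounded increase
of length. Now $H_*(N,o)$ is one-dimensional and is spanned by $\phi_*[T]$. By Lemma 3.1,
the map $w\mapsto\Theta_*([T]\times w)$ is therefore an isomorphism in $\cal Q$ from
$H_*(Y_o^t)$ to $H_{*+n}(Y^t,Y_o^t)$. In particular, after a bounded increase of $t$, every
relative class has the form $\Theta_*([T]\times w)$. The boundary of this class is the
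difference of the contributions of $s=1$ and $s=0$, which is $\pm Dw$. \hb

Let $\beta_j\in[0,+\infty]$ be the least integer such that, for all integers $t$, every
$j$-cycle of $A^t$ which bounds in $A$ already bounds in $A^{t+\beta_j}$.

\head{Theorem 3.3.} {\it Assume (S). For every Finsler metric on $N$ the numbers $\beta_j$
are finite, and $\beta_j=O(\log j)$.}

\head{Proof.} Let $z\in A^t$ be a $j$-cycle which bounds in $A$. Let $w$, of degree
$j-n+1$, be given by Lemma 3.2.

\head{Step 1.} {\it Finiteness.}

Let $\varepsilon:A\to\Fp$ be the augmentation, and apply $1\otimes\varepsilon$ to
(\ref{3.1}). We find that $z$ is homologous to $z'u$ in $A^{t+2C}$, where
$z'=(1\otimes\varepsilon)w\in A^{t+C}$. Since $U$ is not a zero divisor, $z'$ bounds in $A$.
Thus $\beta_j\le\beta_{j-n+1}+2C$, where $\beta_i=0$ for $i<0$.

\head{Step 2.} {\it A splitting of $A$.}

Let $Z_i$ be the space of $i$-cycles. By induction on $t$, choose a complement $E_i$ of
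$Z_i$ in $A_i$ such that $A_i^t=(Z_i\cap A^t)\oplus(E_i\cap A^t)$ for all $t$. Then $A$ is
the direct sum of the filtered complexes
$$A\langle i\rangle=Z_i\oplus E_{i+1},\qquad\mbox{and}\qquad
H_*(A\langle i\rangle^t)=H_i(A^t).$$
We claim that a cycle of $(A\langle i\rangle\otimes A\langle i'\rangle)^t$ which bounds at
some level bounds at the level $t+\max(\beta_i,\beta_{i'})$.

Let a variable $\tau$ act by raising the level by one. Then
$\bigoplus_tA\langle i\rangle^t$ is a free graded $\Fp[\tau]$-resolution of
$\bigoplus_tH_i(A^t)$. The torsion submodule of the latter is killed by $\tau^{\beta_i}$.
The quotient by it is torsion free and bounded below, hence free. So the resolution is
homotopy equivalent to the sum of a free module and a complex on which $\tau^{\beta_i}$ is
null-homotopic. Tensoring two such decompositions over $\Fp[\tau]$ proves the claim.

\head{Step 3.} {\it Cutting $z$ in the middle degree.}

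Let $j>4n$. Choose $m\equiv1\pmod{n-1}$ with $|m-j/2|\le n$. Let $\Pi$ be the projection of
$A$ onto $\bigoplus_{i\le m}A\langle i\rangle$. It is a filtered chain map with $\Pi1=1$
and $\Pi z=0$. Applying $\mu(\Pi\otimes1)$ to (\ref{3.1}), we see that
\begin{equation}\label{3.2}
-z\ \mbox{ is homologous to }\ \mu(\theta\otimes1)w\ \mbox{ in }A^{t+2C},
\qquad\mbox{where }\ \theta(a)=\Pi(au)-\Pi(a)u.
\end{equation}
The chain map $\theta$ raises the level by at most $C$. Since
$A\langle i\rangle u\subset A\langle i+n-1\rangle\oplus A\langle i+n\rangle$, it vanishes on
$A\langle i\rangle$ unless $m-n<i\le m$. So in (\ref{3.2}) we may replace $w$ by its
component $w'$ in $\bigoplus_{m-n<i\le m}A\langle i\rangle\otimes A$, which is again a cycle.

The only multiple of $n-1$ in this range of $i$ is $m-1=k(n-1)$. Therefore
$[w']=U^k\otimes y$ in $H_*(A\otimes A)$ for some $y$. We have $\theta_*U^k=-U^{k+1}$,
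because $\deg U^{k+1}=m+n-2>m$. Then (\ref{3.2}) gives $U^{k+1}y=[z]=0$. Hence $y=0$, and
$w'$ bounds.

Every non-zero component of $w'$ lies in some $A\langle i\rangle\otimes A\langle i'\rangle$
with $i\le m$ and $i'\le j-m$. Step 2 and (\ref{3.2}) now give
\begin{equation}\label{3.3}
\beta_j\le 2C+\max\{\beta_i\,|\,i\le j/2+n\}.
\end{equation}
Together with Step 1, this proves the theorem. \hb

We now return to free loops. When $\CG(P,F)$ is finite, put
\begin{equation}\label{3.4}
\Sigma=\{L(c)/\hat i(c)\;|\;c\in\CG(P,F),\ \hat i(c)>0\},\qquad R=(3n+2)\max\Sigma,
\end{equation}
with $R=0$ if $\Sigma$ is empty. Neither $\Sigma$ nor $R$ depends on $p$.

\head{Theorem 3.4.} {\it Suppose that the universal cover $N$ of $P$ satisfies (S) and that
$\CG(P,F)$ is finite. Let $X$ be a component of $\Lm P$ with $H_j(X)\ne0$ for infinitely
many $j$.

(i) The dimension of $K_*(X,t)$ is bounded in $t$.

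(ii) There is a $\sg\in\Sigma$ such that, for all large $j$, one has $H_j(X_{\sg j-R})=0$,
and $H_j(X_{\sg j+R})\to H_j(X)$ is an isomorphism.}

\head{Proof.} {\bf Step 1.} {\it Estimates with an error $o(j)$.}

Lift $F$ to $N$. Let $t_k$ be the least integer $t$ such that $U^k$ has a representative in
$A^t$. This sequence is subadditive, so $t_k/(k(n-1))$ has a limit $\sg\ge0$.

Call a family $V$ {\it small on the left} if for each $\ep>0$ there is a $C_\ep$ such that,
with $e_j=\ep j+C_\ep$, the map $V_t\to V_{t+e_j}$ is zero in degree $j$ whenever
$t\le\sg j-e_j$. Call it {\it small on the right} if the same holds whenever
$t\ge\sg j+e_j$. Each of these two classes contains the negligible families. Each is closed
under subobjects, quotients, extensions, and shifts of the degree or the level by a
constant.

By Theorem 3.3 and the definition of $\sg$, the family $H_*(\Om^t)$ is small on the left.
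For the same reasons, the kernel and the cokernel of $H_*(\Om^t)\to H_*(\Om)$ are small on
the right. So $H_*(\Om,\Om^t)$ is small on the right.

The fiber of $X\to P$ is a finite union of spaces of paths between two points of $N$. Each
of these is homotopy equivalent to $\Om$, with bounded increase of length. By Lemma 3.1,
$H_*(X_t)$ is small on the left and $H_*(X,X_t)$ is small on the right. Hence $K_*(X,t)$ and
the cokernel of $H_*(X_t)\to H_*(X)$ are small on the right. In terms of bars, for each
$\ep>0$ and a suitable $C_\ep$:
\begin{equation}\label{3.5}
\begin{array}{l}
\mbox{every finite bar of degree $j$ has length at most $4e_j$;}\\[2pt]
\mbox{every infinite bar of degree $j$ begins within $2e_j$ of $\sg j$.}
\end{array}
\end{equation}

{\bf Step 2.} {\it Bounded errors.}

Let $j>3n$. By (\ref{2.3}), each finite end of a bar of degree $j$ lies at distance less
than $R$ from $\sg'j$ for some $\sg'\in\Sigma$. There are infinite bars of arbitrarily large
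degree, and $\Sigma$ is finite. So (\ref{3.5}) shows that $\sg\in\Sigma$.

Now fix $\ep$ so that distinct elements of $\Sigma$ differ by more than $4\ep$. For large
$j$, (\ref{3.5}) forces both ends of a finite bar to belong to the same $\sg'$. It also
forces the left end of an infinite bar to belong to $\sg$. For large $j$, the finite bars
belonging to $\sg'\ne\sg$ do not meet $[\sg j-R,\sg j+R]$. This proves (ii).

We have also shown that finite bars of large degree have length at most $2R$. In the
remaining degrees their lengths are bounded by (\ref{3.5}). So a finite bar containing $t$
ends within a bounded distance of $t$. The number of such ends is bounded by Lemma 2.1 (i)
and (ii). This proves (i). \hb

\section{A Smith inequality for vanishing classes}

The total Betti number of $X_t$ tends to infinity with $t$, so the usual Smith inequality is
too weak for us. We need a version for the kernels (\ref{2.1}).

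Let $Z\subset X$ be the fixed set of $\Z_p$. Put $Z_t=Z\cap X_t$, and define $K_j(Z,t)$ as
in (\ref{2.1}). For a parity $e\in\{0,1\}$ let
$$k_e(X,t)=\sum_{j\equiv e\ ({\rm mod}\ 2)}\dim K_j(X,t),$$
and define $k_e(Z,t)$ in the same way.

\head{Theorem 4.1.} {\it Suppose that $\CG(P,F)$ is finite and that every class of parity
$e$ in $H^*(X)$ lifts. Then for all $t>0$,
\begin{equation}\label{4.1}
k_e(Z,t)\le k_e(X,t).
\end{equation}
If equality holds, then $\Delta$ vanishes on $H_{j-1}(X_t)$ and on $K_j(X,t)$ for every $j$
of parity $e$.}

\head{Proof.} Fix $t$ and a sufficiently large integer $m$ of parity $e$. Let $Q(X)$ be the
cokernel of $H^m_{S^1}(X)\to H^m_{S^1}(X_t)$, and define $Q(Z)$ likewise.

\head{Step 1.} {\it $\dim Q(Z)=k_e(Z,t)$.}

Let $V$ be an $S^1$-space on which $\Z_p$ acts trivially. Restriction to $\Z_p$, followed by
the K\"unneth projection, gives a natural map
$$H^m_{S^1}(V)\longrightarrow H^m(V\times B\Z_p)\longrightarrow
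\bigoplus_{i\ge0}H^{m-2i}(V)\otimes H^{2i}(B\Z_p).$$
The map $H^*(BS^1)\to H^*(B\Z_p)$ is an isomorphism onto the even part. So the Borel
spectral sequence for $S^1$ injects at $E_2$ into the one for $\Z_p$. The latter
degenerates, and hence so does the former. The displayed map is then an isomorphism on
associated graded spaces, and thus an isomorphism.

Apply this to $Z$ and $Z_t$. The cokernel of $H^j(Z)\to H^j(Z_t)$ is dual to $K_j(Z,t)$, and
the claim follows.

\head{Step 2.} {\it $Q(X)$ maps onto $Q(Z)$.}

Take a large multiple $l$ of $p$. The space $X_t$ retracts $\Z_p$-equivariantly onto its
broken geodesics with $l$ equally spaced vertices, which form an open subset of $P^l$.
By the localization theorem (cf. Chapter VII of \cite{Bre}), $H^{m+1}_{\Z_p}(X_t,Z_t)=0$
for large $m$.

The Borel construction for $\Z_p$ is a circle bundle over the one for $S^1$, with Euler
class divisible by $p$. So $H^{m+1}_{S^1}(X_t,Z_t)$ injects into
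$H^{m+1}_{\Z_p}(X_t,Z_t)$ and vanishes as well. Thus $H^m_{S^1}(X_t)\to H^m_{S^1}(Z_t)$ is
onto, and so is $Q(X)\to Q(Z)$.

\head{Step 3.} {\it An upper bound for $\dim Q(X)$.}

Let $I^j$ be the image of $H^j(X)\to H^j(X_t)$. Compare the Borel spectral sequences of $X$
and $X_t$ for $S^1$. In total degree $m$, only the terms $E^{m-j,j}$ with $j$ of parity $e$
occur. By hypothesis, these terms consist of permanent cycles for $X$. For $X_t$ they
vanish unless $m-j\ge2$, since $m$ is large. Also $d_2$ is given by $\pm\Delta^*$.

Filter $Q(X)$ by the images of the Serre filtration. Its graded piece with index $j$ is then
a subquotient of
$$\frac{\ker\big(\Delta^*:H^j(X_t)\to H^{j-1}(X_t)\big)}{I^j+\Delta^*H^{j+1}(X_t)}.$$
This space has dimension at most $\dim\big(H^j(X_t)/I^j\big)=\dim K_j(X,t)$. Summing over
$j$ and using Steps 1 and 2, we obtain (\ref{4.1}).

Equality in (\ref{4.1}) forces $\Delta^*H^j(X_t)=0$ and $\Delta^*H^{j+1}(X_t)\subset I^j$
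for every $j$ of parity $e$. As $K_j(X,t)$ is the annihilator of $I^j$, these are the duals
of the two assertions. \hb

\section{Symmetries of the critical modules}

A group $G$ of isometries preserves the energy and commutes with the circle action. It
therefore permutes the summands in (\ref{2.2}) and commutes with $\Delta$. We write $G_c$
for the stabilizer of the circle $S^1\cdot c$.

\head{Theorem 5.1.} {\it Let $N$ be a compact simply connected rational homology sphere of
odd dimension $n\ge5$. Let $F$ be a Finsler metric on $N$ with $\CG(N,F)$ finite, and let
$G$ be a finite group of isometries. Then for every sufficiently large prime $p$, the
following holds in the Grothendieck group of finite dimensional $\Fp[G]$-modules: some
one-dimensional module is an integral linear combination of modules induced from the
stabilizers $G_c$ of closed geodesics.}

\head{Proof.} Put $X=\Lm N$. The critical lengths form finitely many arithmetic
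progressions. So there is a $\delta>0$ such that every sufficiently long interval contains
an open interval of length $\delta$ without critical lengths. Take $p$ so large that (S)
holds and, in the notation of (\ref{3.4}),
\begin{equation}\label{5.1}
p\delta>2R+(n-1)\max\Sigma.
\end{equation}

{\bf Step 1.} {\it Choice of an interval and a degree.}

The $p$-fold iteration identifies $(X,X_t)$ with $(Z,Z_{pt})$. By Lemma 2.2 and Theorem 4.1,
\begin{equation}\label{5.2}
k_0(X,t)\le k_0(X,pt)\qquad\mbox{for all }t>0.
\end{equation}
The step function $k_0(X,\cdot)$ is bounded by Theorem 3.4 (i). It takes its maximum on
some open interval $I$ with positive left end. By (\ref{5.2}), it takes its maximum on all
the intervals $p^kI$, $k\ge0$.

For a large $k$, choose an open interval $I'\subset p^kI$ of length $\delta$ without
critical lengths, and put $J=pI'$. Then:

(a) every closed geodesic with length in $J$ has multiplicity prime to $p$;

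(b) for all $t\in J$, equality holds in (\ref{4.1}) with $e=0$.

By (b) and Theorem 4.1,
\begin{equation}\label{5.3}
\Delta=0\quad\mbox{on }H_{\rm odd}(X_t)\mbox{ and on }K_*(X,t),\qquad\mbox{for }t\in J.
\end{equation}

Let $\sg$ be given by Theorem 3.4. By (\ref{5.1}) there is a $j\equiv1\pmod{n-1}$ with
$[\sg j-R,\sg j+R]\subset J$. This $j$ is odd, and it is large when $k$ is large. By
Lemma 2.2, and because $n\ge5$,
\begin{equation}\label{5.4}
\dim H_j(X)=1,\qquad H_{j+1}(X)=0.
\end{equation}

{\bf Step 2.} {\it Passing one critical level.}

Let $a<b$ lie in $J$, with exactly one critical length in $[a,b)$. Put $W=H_*(X_b,X_a)$, and
let $\partial:W_i\to H_{i-1}(X_a)$ be the boundary map. By (a) and Lemma 2.1 (iii),
$\ker\Delta=\im\Delta$ on $W$.

The image of $\partial$ lies in $K_*(X,a)$. So (\ref{5.3}) gives
$\partial\Delta=\pm\Delta\partial=0$, that is, $\im\Delta\subset\ker\partial$.

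Conversely, $\Delta$ vanishes on $H_j(X_b)$, because $j$ is odd. It also vanishes on
$H_{j+1}(X_b)$, which equals $K_{j+1}(X,b)$ by (\ref{5.4}). Now $\ker\partial$ is the image
of $H_*(X_b)$. So in the degrees $j$ and $j+1$ we have $\ker\partial\subset\ker\Delta$.

Thus $\ker\partial=\im\Delta$ in these two degrees, and the sequence of the pair gives an
exact sequence of $\Fp[G]$-modules
\begin{equation}\label{5.5}
0\to W_{j+1}/\Delta W_j\to H_j(X_a)\to H_j(X_b)\to\Delta W_{j-1}\to0.
\end{equation}
The operator $\Delta$ preserves each summand of (\ref{2.2}). Hence the two outer modules in
(\ref{5.5}) are direct sums over critical circles, with the summands permuted by $G$. They
are therefore sums of modules induced from the groups $G_c$.

\head{Step 3.} {\it Summation.}

Add the relations (\ref{5.5}) over all critical lengths in $[\sg j-R,\sg j+R)$. We find that
$$[H_j(X_{\sg j+R})]-[H_j(X_{\sg j-R})]$$
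is an integral combination of such induced modules. By Theorem 3.4 (ii) and (\ref{5.4}),
this difference is the class of the one-dimensional module $H_j(X)$. \hb

For $n=3$ no large degree satisfies (\ref{5.4}). The next theorem replaces Theorem 5.1 in
that dimension.

\head{Theorem 5.2.} {\it Let $F$ be a Finsler metric on $\R P^3$ with $\CG(\R P^3,F)$
finite. Then there is a non-contractible closed geodesic $c$ such that every isometry
homotopic to the identity maps the circle $S^1\cdot c$ to itself.}

\head{Proof.} Take $p=2$. With $X^0$ and $X^1$ as in Lemma 2.3, let
$d_i(t)=\dim K_*(X^i,t)$. The double of any loop in $\R P^3$ is contractible. So if $Z$ is
the fixed set of $\Z_2$ in $X^0$, doubling identifies $X^0\sqcup X^1$ with $Z$, and
$X^0_t\sqcup X^1_t$ with $Z_{2t}$. By Lemma 2.3, Theorem 4.1 applies to $X^0$ for both
parities. It gives
\begin{equation}\label{5.6}
d_0(t)+d_1(t)\le d_0(2t)\qquad\mbox{for all }t>0.
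\end{equation}

By Theorem 3.4 (i), $d_0$ takes a maximum on some open interval $I$ with positive left end.
By (\ref{5.6}) and induction, $d_0$ is maximal and $d_1$ is zero on every interval $2^kI$,
$k\ge0$. In other words, $H_*(X^1_t)$ injects into $H_*(X^1)$ for $t\in2^kI$.

For large $k$, the interval $2^kI$ contains one of the intervals $[\sg j-R,\sg j+R]$ of
Theorem 3.4 (ii) for $X^1$. Since $H_j(X^1)\ne0$, there are $a<b$ in $2^kI$, with exactly
one critical length in $[a,b)$, such that $W=H_*(X^1_b,X^1_a)\ne0$. By the injectivity just
proved, $W=H_*(X^1_b)/H_*(X^1_a)$ is a subquotient of $H_*(X^1)$.

An isometry homotopic to the identity acts trivially on $H_*(X^1)$, and therefore on $W$.
It also permutes the summands of $W$ in (\ref{2.2}). So it preserves each circle
$S^1\cdot c$ whose summand is non-zero. \hb

\section{Proofs of Theorems 1.1 and 1.2}

We begin with the algebraic obstruction.

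\head{Lemma 6.1.} {\it Every finite non-cyclic group has a subgroup $G$ with the following
property for infinitely many primes $p$. In the Grothendieck group of $\Fp[G]$-modules, no
one-dimensional module is an integral combination of modules induced from cyclic subgroups
of $G$.}

\head{Proof.} We first find a subgroup $G$, a normal subgroup $H\subset G$ of prime order
$r$, and an integer $q>1$ which divides the index of every cyclic subgroup of $G$
containing $H$.

If some Sylow $r$-subgroup is not cyclic, let $G$ be this subgroup, let $H$ be central of
order $r$, and let $q=r$.

Suppose now that all Sylow subgroups are cyclic. If each were central in its normalizer,
Burnside's normal complement theorem would make the group nilpotent, hence cyclic. So some
element $g$ normalizes a Sylow $r$-subgroup $S$ without centralizing it. The induced
automorphism of $S$ has order prime to $r$. Therefore it is non-trivial on the subgroup
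$H\subset S$ of order $r$. Let $G$ be generated by $H$ and $g$, and let $q$ be the index of
the centralizer of $H$ in $G$. A cyclic subgroup containing $H$ lies in this centralizer,
so $q$ divides its index.

By Dirichlet's theorem, infinitely many primes $p\ne r$ are primitive roots mod $r$. For
such a $p$ there are exactly two simple $\Fp[H]$-modules: the trivial one, and one of
dimension $r-1$. The additive function
$$\chi(V)=\frac{r\dim V^H-\dim V}{r-1}$$
takes the values $1$ and $-1$ on them. So $\chi$ is integer valued, equals $\pm1$ on
one-dimensional modules, and vanishes on free $\Fp[H]$-modules.

Let $V$ be induced from a module $V_0$ of a cyclic subgroup $G_0\subset G$. If
$H\not\subset G_0$, then $H$ acts freely on $G/G_0$, so $\chi(V)=0$. If $H\subset G_0$, the
normality of $H$ gives $\chi(V)=[G:G_0]\,\chi(V_0)$. In both cases $q$ divides $\chi(V)$.
Since $q$ does not divide $\pm1$, the lemma follows. \hb

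We shall also use the following remark:
\begin{equation}\label{6.1}
\mbox{\it if a finite group $G$ acts freely by isometries, then each $G_c$ is cyclic.}
\end{equation}
Indeed $G_c$ acts on the prime closed geodesic underlying $c$ by shifts of the parameter.
This defines a homomorphism $G_c\to S^1$, which is injective because the action is free.

\head{Proof of Theorem 1.1.} Suppose that $\Gamma=\pi_1(M)$ is finite and not cyclic, and
that $\CG(M,F)$ is finite. Then every finite cover of $M$, with the lifted metric, has
finitely many prime closed geodesics. By Theorem A, the universal cover $N$ has rational
cohomology $\Q[x]/(x^{h+1})$ with $\deg x=d$.

\head{Case 1.} {\it $d$ is even.}

Every element of $\Gamma$ sends $x$ to $\pm x$. An element fixing $x$ has Lefschetz number
$h+1\ne0$, so it has a fixed point and is the identity. Hence $\Gamma$ has order at most
two, a contradiction.

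\medskip

In the remaining cases $d$ is odd, so $h=1$, and $N$ is a rational homology sphere of
dimension $n=d$.

\head{Case 2.} {\it $n\ge5$ is odd.}

Choose $G\subset\Gamma$ and a large prime $p$ as in Lemma 6.1. By Theorem 5.1 and
(\ref{6.1}), a one-dimensional $\Fp[G]$-module is an integral combination of modules induced
from cyclic subgroups. This contradicts Lemma 6.1.

\head{Case 3.} {\it $n=3$.}

By Perelman's elliptization theorem (cf. \cite{MoT}), we may write $M=S^3/\Gamma$, with
$\Gamma\subset SO(4)$ acting freely. An abelian group acting freely and linearly on a
sphere is cyclic. So $\Gamma$ is not abelian.

The group $SO(4)/\{\pm I\}$ is $SO(3)\times SO(3)$, and subgroups of odd order in $SO(3)$
are cyclic. Hence subgroups of odd order in $SO(4)$ are abelian. Thus $\Gamma$ contains an
involution. This involution acts freely, so it is $-I$.

The group $G=\Gamma/\{\pm I\}$ acts freely on the cover $\R P^3$ of $M$, by isometries of
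the lifted Finsler metric. These isometries are homotopic to the identity, because $SO(4)$
is connected. By Theorem 5.2, $G=G_c$ for some closed geodesic $c$. By (\ref{6.1}), $G$ is
cyclic. A central extension of a cyclic group is abelian, so $\Gamma$ is abelian. This
contradiction finishes the proof. \hb

\head{Proof of Theorem 1.2.} Katok's metrics on $S^n$ are defined by Hamiltonians
$|\xi|+\xi(V)$ on $T^*S^n$, where $V$ is a small generic Killing field of the round metric,
taken from the Lie algebra of a maximal torus of $SO(n+1)$ (cf. \cite{Zil}). They have
finitely many prime closed geodesics, and they are invariant under that torus and under
$-I$. A cyclic group acting freely and linearly lies in a maximal torus if $n$ is odd, and
in $\{\pm I\}$ if $n$ is even. So these metrics descend to every lens space.

Conversely, suppose that $\CG(M,F)$ is finite. If $M$ is a spherical space form, then
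$\pi_1(M)$ is cyclic by Theorem 1.1, so $M$ is a lens space. If $\dim M=3$, then $\pi_1(M)$
is finite by Theorem B. By elliptization $M$ is a spherical space form, and the previous
case applies. \hb

\head{Proof of Corollary 1.3.} Every finite cyclic group occurs by Theorem 1.2, and no other
finite group occurs by Theorem 1.1.

Suppose that $\CG(M,F)$ is finite and that $\pi_1(M)$ is infinite and residually finite.
Every non-trivial conjugacy class is represented by a closed geodesic. So $\pi_1(M)$ is
covered by the conjugates of finitely many cyclic subgroups. By \cite{BCEL}, an infinite
residually finite group with this property is infinite cyclic or infinite dihedral. Then $M$
or a double cover of $M$ has fundamental group $\Z$. This contradicts Theorem B. \hb

\end{document}
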